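# A categorical Jacquet–Langlands correspondence for $p$-adic locally analytic representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a $p$-adic field and $D$ the division algebra over $F$ of invariant $1/n$. At a regular infinitesimal character, we show that the locally analytic Jacquet–Langlands functor is a sum of $n$ functors, each of which exhibits the derived category of $D^\times$ as a Verdier quotient of that of $\mathrm{GL}_n(F)$. Their left adjoints are realized in the cohomology of the Drinfeld space. These adjoints are fully faithful, and their images generate. Hence the Jacquet–Langlands functor is conservative and monadic. No admissibility or unitarity is assumed.

## 1. Introduction

This paper compares, as categories, the locally analytic representation theories of a general linear group and of a division algebra.

Let $F/\mathbb Q_p$ be a finite extension contained in $C=\mathbb C_p$, let $n\ge2$, and put $d=n-1$. Let $G=\mathrm{GL}_n(F)$ and $G'=D^\times$, where $D$ has invariant $1/n$. The Lubin–Tate space $\mathcal M$ of infinite level over $C$ has two period maps
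$$X\supset\Omega\xleftarrow{\ \pi\ }\mathcal M\xrightarrow{\ \pi'\ }X'.$$
Here $X$ and $X'$ are projective spaces of dimension $d$, and $\Omega$ is the complement of the rational hyperplanes. The map $\pi$ is a $G'$-torsor and $\pi'$ is a $G$-torsor.

A representation $\sigma$ of $G$ descends along $\pi'$ to a sheaf $\mathcal F_\sigma$. For an admissible unitary Banach representation $\Pi$, Scholze's groups $\mathcal S^k(\Pi)=H^k(X',\mathcal F_\Pi)$ are admissible representations of $G'$ [Sch1]. For locally analytic $\sigma$ over $C$, put
$$\mathcal{JL}(\sigma)=R\Gamma_{\text{proét}}(X',\mathcal F_\sigma\otimes_C\widehat{\mathscr O}).$$
Dospinescu and Rodríguez Camargo proved [DRC, Theorem 7.2.1 and the proof of Theorem 7.2.2] that
$$H^k\mathcal{JL}(\Pi^{\rm la}\widehat\otimes C)=\mathcal S^k(\Pi)^{\rm la}\widehat\otimes C.\tag{1.1}$$

The classical correspondence is more than a functor. For smooth representations, the Grothendieck group of $G'$ is the quotient of that of $G$ by the induced representations [Bad]. This suggests two questions.

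**Question 1.1.** Is the locally analytic representation theory of $G'$ a quotient of that of $G$? How much of a representation of $G$ does $\mathcal{JL}$ lose?

### The correspondence

Let $D(G)$ be the derived category of solid locally analytic representations over $C$ [RJRC]. Let $Z$ be the centre of $U(\mathfrak{gl}_n(C))$, which acts through the chosen embedding $F\subset C$. We impose no condition at the other embeddings. A character $\chi$ of $Z$ is *regular* if its Harish-Chandra parameters $\lambda_1,\dots,\lambda_n$ are distinct. They may be integral. Let $D(G)_\chi\subset D(G)$ consist of the complexes with $(\ker\chi)$-power torsion cohomology.

**Theorem 1.2** (Theorem 6.1). *Let $\chi$ be regular. Then $\mathcal{JL}\colon D(G)_\chi\to D(G')_\chi$ is a direct sum $\mathcal{JL}_1\oplus\dots\oplus\mathcal{JL}_n$, and the following hold.*

1. *Each $\mathcal{JL}_i$ has a fully faithful left adjoint $\mathrm{Dr}_i$, which is a summand of $\tau\mapsto R\Gamma_c(\Omega,\mathcal F_\tau\otimes\widehat{\mathscr O})[2d]$. In particular*
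$$D(\mathrm{GL}_n(F))_\chi/\ker\mathcal{JL}_i\xrightarrow{\ \sim\ }D(D^\times)_\chi.$$
2. *Every object of $\ker\mathcal{JL}_i$ is a finite successive extension of complexes of global sections of equivariant sheaves on the Grassmannians $\mathrm{Gr}_r(F)$, $0<r<n$.*
3. *The kernels of the $\mathcal{JL}_i$ intersect in zero. The images of the $\mathrm{Dr}_i$ generate $D(G)_\chi$ under colimits, and $D(G)_\chi$ is monadic over $D(G')_\chi^{\,n}$.*

Parts (1) and (2) are the categorical form of the classical picture. Part (3) has no smooth counterpart: every representation with regular infinitesimal character, including a principal series, is built from the cohomology of the Drinfeld tower. We prove the theorem over the whole regular locus of $\operatorname{Spec}Z$ at once, so the representations need not have an infinitesimal character.

### Generic $\mathfrak n$-cohomology

Part (3) rests on the following analogue of Casselman's submodule theorem. Let $\mathfrak n^0\subset\mathscr O_X\otimes\mathfrak{gl}_n$ be the bundle of nilradicals of the stabilizers.

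**Theorem 1.3** (Theorem 5.1). *For every nonzero $\sigma\in D(G)$, the complex $R\Gamma(\mathfrak n^0,\mathscr O_X\otimes\sigma)$ has a nonzero stalk on $\Omega$.*

No finiteness or regularity is assumed. We borrow from Beilinson and Bernstein [BB2] the idea of enlarging a support along one $\mathbb P^1$-fibration at a time. They work with finitely generated modules. Here local analyticity replaces finite generation: it forces a vector field to have a kernel on certain stalks.

### Applications to the two towers

Let $\delta=\prod_{i<j}(\lambda_i-\lambda_j)^2\in Z$. We deduce three consequences.

- If $\Pi$ is admissible unitary and $\delta$ is not locally nilpotent on $\Pi^{\rm la}\widehat\otimes C$, then some $\mathcal S^k(\Pi)$ is nonzero. If twists by $\mathscr O(k)$ are allowed, non-vanishing holds for every nonzero $\sigma\in D(G)$ (Corollary 6.2).
- The Jacquet–Langlands character identity holds in the form of an isomorphism of $\mathfrak n$-cohomology groups (Corollary 6.3).
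- Ext groups between the compactly supported cohomologies of $k$-forms on the Drinfeld tower are Ext groups of $D^\times$ (Corollary 6.4).

Non-vanishing of Scholze's functor for $\mathrm{GL}_2(\mathbb Q_p)$ is studied in [Paš], [DPS] and [HW], and the amplitude of $\mathcal{JL}$ in [Xia]. Kohlhaase [Koh] and Taylor [Tay] transferred certain equivariant vector bundles between the towers. The use of locally analytic functions for such transfers is due to Pan [Pan], and was developed in [DRC], [LSW] and [Jia]. Ardakov [Ard] proved a localization theorem for admissible representations, and [Sch2] uses derived analytic localization for real groups. Sections 3 and 4 adapt these ideas to arbitrary solid representations. To my knowledge, Theorems 1.2 and 1.3 are new even for $\mathrm{GL}_2(\mathbb Q_p)$.

The results stop short of a correspondence between irreducible admissible representations. We do not claim that $\mathrm{Dr}_i$ preserves admissibility or that $\mathcal{JL}_i$ preserves irreducibility. Conservativity of the untwisted functor at singular characters is also not proved.

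### Outline of the paper

Section 2 collects the tools. Section 3 proves the localization theorem, and Section 4 transfers sheaves between the towers. Section 5 proves Theorem 1.3. Section 6 combines these results.

### Conventions

Vector spaces are solid, and $\otimes$ is the solid tensor product over $C$. Banach spaces of countable type and their filtered colimits are flat. Analytic spaces carry the Berkovich topology. We trivialize Tate twists. We write $\mathrm{CE}$ for the Chevalley–Eilenberg cochain complex.

## 2. Preliminaries

This section fixes notation and recalls the input from geometric Sen theory. Whatever is said about $(G,X)$ in Sections 2 and 3 also applies to $(G',X')$, and the corresponding objects carry a prime.

### 2.1. General notations

Let $\mathfrak g=\mathfrak{gl}_n(C)$ be the factor of $\operatorname{Lie}G\otimes_{\mathbb Q_p}C$ given by $F\subset C$, and let $\mathfrak g'=D\otimes_FC$. Their enveloping algebras have the same centre $Z=C[\lambda_1,\dots,\lambda_n]^{S_n}$. Put
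$$T=C[\lambda_1,\dots,\lambda_n][\delta^{-1}],\qquad U=U(\mathfrak g),\qquad U_T=U\otimes_ZT.$$
The ring $T$ is étale over $Z$. For a $Z$-linear abelian category $\mathcal B$, let $\mathcal B_T$ be the category of objects with a $T$-action extending that of $Z$.

On $X$ we have the bundles $\mathfrak n^0\subset\mathfrak p^0\subset\mathscr O\otimes\mathfrak g$ and $\mathfrak m^0=\mathfrak p^0/\mathfrak n^0$. The canonical bundle is $\omega=\det\mathfrak n^0$. Let $\widetilde Z$ be the centre of $U(\mathfrak m)$.

The ring $Z$ acts on $\mathfrak n$-invariants and on $\mathfrak n$-coinvariants through Harish-Chandra maps $\gamma^{\rm inv},\gamma^{\rm co}\colon Z\to\widetilde Z$. We use two standard facts.

- **(H1)** For an $\mathfrak m$-module $E$, the action through $\gamma^{\rm co}$ on $\det\mathfrak n\otimes E$ is the action through $\gamma^{\rm inv}$ on $E$.
- **(H2)** Passing to the opposite parabolic exchanges $\gamma^{\rm inv}$ and $\gamma^{\rm co}$.

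We view $\widetilde Z$ as a $Z$-algebra through $\gamma^{\rm co}$. Then $\widetilde Z\cong Z[x]/\prod_i(x-\lambda_i)$, so $T\otimes_Z\widetilde Z=T^n$. Let $\varepsilon_1,\dots,\varepsilon_n$ be its primitive idempotents.

### 2.2. Solid locally analytic representations

Let $\mathrm{Rep}(G)$ be the Grothendieck abelian category of solid locally analytic representations. For a compact open subgroup $K$, the category $\mathrm{Rep}(K)$ consists of the comodules over $C^{\rm la}(K)=C^{\rm la}(K,C)$; see [RJRC] or [DRC, §2.3].

Call $\sigma$ *cofree* if it is a filtered colimit of representations whose restrictions to $K$ have the form $C^{\rm la}(K)\otimes N$. The orbit map embeds any $\sigma$ in the cofree representation $I(\sigma)$ coinduced from the trivial group. If $\sigma\in\mathrm{Rep}(G)_T$, then $\sigma$ is a summand of $T\otimes_Z\sigma$, because $T$ is étale. It therefore embeds in $T\otimes_ZI(\sigma)$, which is cofree because $T$ is flat.

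Let $D(G)_T$ be the derived category of $\mathrm{Rep}(G)_T$. Let $\lambda\in\operatorname{Spec}T$ lie above a regular $\chi$. Forgetting $T$ identifies the complexes with $\lambda$-power torsion cohomology with $D(G)_\chi$. Indeed, $Z\to T$ is an isomorphism on completions at $\lambda$, so the $\lambda$-component of $T\otimes_Z-$ is an inverse.

**Lemma 2.1** (Poincaré lemma). *Let $W$ be a polydisc in an affine chart of $X$, let $B=\mathscr O(W)$, and let $E$ be a solid $B$-module. Let $\mathfrak n^0$ act $B$-linearly on $E\otimes C^{\rm la}(K)$ through the left or the right regular action. Then its higher cohomology vanishes, and*
$$(E\otimes C^{\rm la}(K))^{\mathfrak n^0}=E\otimes_B(B\otimes C^{\rm la}(K))^{\mathfrak n^0}.$$

*Proof.* First take $E=B$. Complete a basis of the abelian Lie algebra $\mathfrak n^0(W)$ to a basis of $B\otimes_{\mathbb Q_p}\operatorname{Lie}G$. In the resulting coordinates of the second kind around a point of $K$, the basis of $\mathfrak n^0$ acts by $\pm\partial/\partial t_1,\dots,\pm\partial/\partial t_d$.

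Write $B\otimes C^{\rm la}(K)$ as a colimit over radii of analyticity. A sufficiently long transition map factors through restrictions between finite products of polydisc algebras in these coordinates. Integration converges after shrinking a polydisc, so the transition maps kill higher cohomology.

Thus the complex resolves its $H^0$. It is bounded with flat terms, so the augmented complex remains exact after applying $E\otimes_B-$. ∎

### 2.3. Equivariant sheaves

For a sheaf $\mathcal N$ of solid vector spaces and a compact set $W$, let $\mathcal N(W)$ be the colimit of the sections on neighbourhoods of $W$. We use the following general facts.

- Isomorphisms of sheaves are detected on stalks.
- A compact analytic space of dimension $m$ has cohomological dimension at most $m$ [Ber, §3.2].
- On such a space, $R\Gamma$ is a filtered colimit of finite Čech complexes. It therefore commutes with colimits and with tensoring by a complex of solid vector spaces.
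- On a profinite set, $\Gamma$ is exact.

An *equivariant sheaf* on $X$ or $\Omega$ is a $G$-equivariant sheaf $\mathcal N$ of solid $\mathscr O$-modules with the following additional structure. For each compact analytic domain $W$, and each compact open $K$ stabilizing $W$, the action of $K$ on $\mathcal N(W)$ is given as a solid locally analytic representation. These structures are compatible with restriction, multiplication and conjugation.

The bundle $\mathfrak p^0$ acts $\mathscr O$-linearly on an equivariant sheaf. Let $\mathrm{Sh}(X)$ and $\mathrm{Sh}(\Omega)$ be the abelian categories of equivariant sheaves killed by $\mathfrak n^0$. They are $\widetilde Z$-linear, and the action of $Z$ derived from the group action factors through $\gamma^{\rm co}$. The idempotents $\varepsilon_i$ give decompositions
$$\mathrm{Sh}(X)_T=\prod_i\mathrm{Sh}(X)_i,\qquad \mathrm{Sh}(\Omega)_T=\prod_i\mathrm{Sh}(\Omega)_i.$$
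For $j\colon\Omega\hookrightarrow X$, extension by zero $j_!$ preserves these categories. It is an exact left adjoint of $j^*$, and $j^*j_!=\mathrm{id}$.

These categories have enough acyclic objects. Let $\rho\colon X^c\to X$ be the Stone space of the Boolean algebra generated by the compact analytic domains. It is a profinite cover, and $G$ acts smoothly on its locally constant functions. Hence $\mathcal N\to\rho_*\mathbb Q\otimes_{\mathbb Q}\mathcal N=\rho_*\rho^{-1}\mathcal N$ is a functorial equivariant embedding into an acyclic sheaf. We obtain
$$R\Gamma\colon D(\mathrm{Sh}(X)_i)\longrightarrow D(G)_T,$$
lifting ordinary sheaf cohomology.

All functors derived below have finite cohomological dimension. They are therefore computed on unbounded complexes by termwise acyclic resolutions.

### 2.4. Locally analytic functions at infinite level

By [DRC, Theorem 6.1.1], the $G$-locally analytic and $G'$-locally analytic sections of $\widehat{\mathscr O}_{\mathcal M}$ coincide. Let $\mathscr A$ be the resulting sheaf on the Berkovich space of $\mathcal M$.

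**Proposition 2.2** (Dospinescu–Rodríguez Camargo).

1. *The bundles $\mathfrak n^0$ and $\mathfrak n'^0$ kill $\mathscr A$. Over $\mathscr A$, the Levi torsors of the two opposite flag varieties are equivariantly identified. In particular $\mathfrak m^0\cong\mathfrak m'^0$ and $\omega\cong\omega'^{-1}$. Moreover $\mathfrak p^0\times_{\mathfrak m^0}\mathfrak p'^0$ kills $\mathscr A$.*
2. *Let $\operatorname{Spa}R\subset\mathcal M/K$ be a sufficiently small affinoid with toric coordinates. Let $\mathcal U$ be its preimage and $A=\widehat{\mathscr O}(\mathcal U)^{\rm la}$. Then $R\Gamma(\mathcal U,\widehat{\mathscr O})^{RK\text{-la}}=A$, and the orbit map is an isomorphism*
$$A\otimes_RA\xrightarrow{\ \sim\ }(C^{\rm la}(K)\otimes A)^{\mathfrak n^0}.$$
3. *The solid $R$-module $A$ is flat, and $R\to A$ is universally injective.*

*Statements (2) and (3) also hold for $G'$.*

*Proof.* Part (1) is [DRC, Corollary 5.3.4, Theorems 6.2.1 and 6.3.1, Proposition 6.4.1]. The fibre product in its last assertion is the kernel of the anchor map on the space of isomorphisms between the two Levi torsors.

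The first assertion of (2) is [DRC, Theorem 6.2.1]. By [DRC, (6.3.4)], which comes from [RC2], the orbit map identifies $A\otimes_R\widehat{\mathscr O}$ with $C^{\rm la}(K,\widehat{\mathscr O})^{\mathfrak n^0}$. Evaluating on $\mathcal U$ and taking locally analytic vectors in the second factor gives the displayed isomorphism.

For (3), write $C^{\rm la}(K,\widehat{\mathscr O})^{\mathfrak n^0}$ as the colimit of its subsheaves of fixed radius of analyticity. These are relative locally analytic orthonormalizable Banach sheaves with zero geometric Sen operator. Sen theory on the toric tower ([RC1, Theorem 2.4.4], recalled in [DRC, §2.4]) descends them to $R$-modules $A_h$ that become orthonormalizable on a finite étale cover. Hence the $A_h$ are flat, and $A=\varinjlim A_h$.

Evaluation at $1\in K$ splits $R\to A_h$ after extension to $\widehat{\mathscr O}$. So the coordinates of $1$ in an orthonormal basis generate the unit ideal, which gives universal injectivity. For $G'$, apply the same results to the dual local Shimura datum. ∎

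## 3. Localization of locally analytic representations

We now show that $R\Gamma\colon D(\mathrm{Sh}(X)_i)\to D(G)_T$ is an equivalence. We treat algebraic sheaves first, then analytic sheaves, and finally the group action.

### 3.1. Algebraic localization

Let $\widetilde{\mathscr D}=(\mathscr O\otimes U)/\mathfrak n^0(\mathscr O\otimes U)$ on the algebraic variety $X$, and put $\mathscr D_i=\varepsilon_i(\widetilde{\mathscr D}\otimes_ZT)$. Let $q\colon Y\to X$ be the full flag variety, with the analogous sheaf $\widetilde{\mathscr D}_Y$. We use two theorems of Beilinson and Bernstein [BB1, BB2]. The first is
$$R\Gamma(Y,\widetilde{\mathscr D}_Y)=U\otimes_Z\operatorname{Sym}\mathfrak t.\tag{3.1}$$
The second says that $R\Gamma$ is a derived equivalence on twisted $\mathscr D_Y$-modules for every regular twist, over any algebraically closed field of characteristic zero.

**Lemma 3.1.** *We have $R\Gamma(X,\mathscr D_i)=U_T$. For every quasi-coherent $\mathscr D_i$-module $\mathcal E$, the map $\mathscr D_i\otimes^L_{U_T}R\Gamma(\mathcal E)\to\mathcal E$ is an isomorphism.*

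*Proof.* Extend the $i$-th map $\widetilde Z\to T$ to $\operatorname{Sym}\mathfrak t$, and put $\mathscr D_{Y,i}=\widetilde{\mathscr D}_Y\otimes_{\operatorname{Sym}\mathfrak t}T$. Formula (3.1) for the Levi subgroup gives $Rq_*\mathscr D_{Y,i}=\mathscr D_i$. The first claim then follows from (3.1).

Consequently the cone of the map in the second claim has no cohomology. It remains to see that a bounded quasi-coherent complex $\mathcal K$ with $R\Gamma(\mathcal K)=0$ vanishes.

Put $\mathcal K_Y=\mathscr D_{Y,i}\otimes^L_{q^{-1}\mathscr D_i}q^{-1}\mathcal K$, so that $Rq_*\mathcal K_Y=\mathcal K$. For every geometric point $\kappa$ of $\operatorname{Spec}T$, the complex $\mathcal K_Y\otimes^L_T\kappa$ has no cohomology. Its twist is regular, so it is zero. Since $T$ is noetherian, $\mathcal K_Y=0$. ∎

### 3.2. Solid modules

Let $\operatorname{Spec}C[z]$ be a standard affine chart of $X$. Write $\mathscr O_x[z]$ for the localization of the analytic local ring $\mathscr O_x$ at an equation of the hyperplane at infinity.

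**Lemma 3.2.** *Suppose that $x,w\in X$ are not both at infinity. Then $\mathscr O_x[z]\otimes^L_{C[z]}\mathscr O_w[z]$ is $\mathscr O_x$ if $x=w$, and is zero otherwise.*

*Proof.* The tensor product is the Koszul complex of the elements $z_a\otimes1-1\otimes z_a$. For an affinoid $W$ in the chart, this complex on $\mathscr O(W\times W)$ resolves $\mathscr O(W)$. A colimit gives the case $x=w$.

If $x\ne w$, then after exchanging them there is $g\in C[z]$ with $|g(w)|<1$, $g^{-1}\in\mathscr O_x$ and $|g^{-1}(x)|<1$. The element $1-g^{-1}\otimes g$ is invertible in $\mathscr O_x\otimes\mathscr O_w$, and it kills the Koszul homology. ∎

**Proposition 3.3.** *Let $\sigma$ be a solid $U_T$-module and $\mathcal N$ a sheaf of solid $\mathscr D_i^{\rm an}$-modules. The natural maps*
$$\sigma\to R\Gamma(X,\mathscr D_i^{\rm an}\otimes^L_{U_T}\sigma),\qquad \mathscr D_i^{\rm an}\otimes^L_{U_T}R\Gamma(X,\mathcal N)\to\mathcal N$$
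*are isomorphisms.*

*Proof.* The sheaf $\mathscr D_i$ is a summand of a filtered colimit of vector bundles. So the first assertion follows from GAGA, Lemma 3.1 and the compatibility of $R\Gamma$ with tensor products.

For the second, cover $X$ by the closed unit polydiscs of the standard charts. The Čech resolution reduces us to a sheaf $\mathcal N$ supported on one of them, inside the chart $\operatorname{Spec}C[z]$. Then $R\Gamma(\mathcal N)$ is a module over the sections of $\mathscr D_i$ on that chart.

Apply Lemma 3.1 to the direct image of $\mathscr D_i$ from the chart. It identifies the stalk at $x$ of the source with
$$\mathscr O_x[z]\otimes^L_{C[z]}R\Gamma(\mathcal N)=R\Gamma(\mathscr O_x[z]\otimes^L_{C[z]}\mathcal N).$$
By Lemma 3.2, the sheaf on the right is the skyscraper with stalk $\mathcal N_x$ at $x$. ∎

The Koszul complex $\Lambda^\bullet\mathfrak n^0\otimes U$ resolves $\widetilde{\mathscr D}$. Hence
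$$\bigoplus_i\mathscr D_i^{\rm an}\otimes^L_{U_T}\sigma=\omega\otimes\mathrm{CE}(\mathfrak n^0,\mathscr O\otimes\sigma)[d].\tag{3.2}$$
Projecting onto the term $\omega\otimes\sigma[d]$ and using $H^d(X,\omega)=C$ defines a trace
$$\mathrm{tr}_i\colon R\Gamma(X,\mathscr D_i^{\rm an}\otimes^L_{U_T}\sigma)\longrightarrow\sigma.$$

**Lemma 3.4.** *The map $\mathrm{tr}_i$ is an isomorphism.*

*Proof.* By Proposition 3.3, we may view $\mathrm{tr}_i$ as an endomorphism of the identity functor, compatible with tensoring by solid vector spaces. So it is multiplication by an element $c$ of the centre $T$ of $U_T$. We show that $c(\lambda)\ne0$ at every closed point $\lambda$.

Fix $x\in X(C)$. Choose a Verma module $\sigma$ on which $T$ acts through $\lambda$, with a vector $v\ne0$ killed by $\mathfrak n_x$, such that $\varepsilon_i$ fixes $\omega_x\otimes v$. Let $\eta$ be the residue class generating the socle of the local cohomology $H^d_x(\omega)$.

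Then $\eta\otimes v$ is killed by $\mathfrak n^0$ and fixed by $\varepsilon_i$. It defines a class in $H^0(X,\mathscr D_i^{\rm an}\otimes^L\sigma)$ whose trace is $v$. ∎

### 3.3. The equivariant statement

By (H1), the left exact functor
$$\Delta^0\colon\mathrm{Rep}(G)\to\mathrm{Sh}(X),\qquad \sigma\mapsto\omega\otimes(\mathscr O\otimes\sigma)^{\mathfrak n^0}$$
is $Z$-linear. By Lemma 2.1, higher $\mathfrak n^0$-cohomology vanishes on cofree representations. Hence $R^k\Delta^0\sigma=\omega\otimes H^k(\mathfrak n^0,\mathscr O\otimes\sigma)$.

Put $\Delta=R\Delta^0[d]$. On $D(G)_T$ it splits as $\bigoplus_i\Delta_i$, and the underlying complexes are the summands in (3.2).

**Theorem 3.5.** *The functors $\Delta_i\colon D(G)_T\rightleftarrows D(\mathrm{Sh}(X)_i)\colon R\Gamma$ are inverse equivalences.*

*Proof.* The space $X$ has cohomological dimension at most $d$. So for cofree $\sigma$ there are functorial equivariant maps
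$$R\Gamma(\Delta_i\sigma)=R\Gamma(\Delta^0_i\sigma)[d]\to H^d(\Delta^0_i\sigma)\to H^d(\omega\otimes\sigma)=\sigma.$$
The top cohomology of $\Delta$ is the sheaf of coinvariants. So for acyclic $\mathcal N$, evaluation gives functorial equivariant maps
$$\Delta_i\Gamma(\mathcal N)\to\varepsilon_i(\mathscr O\otimes\Gamma(\mathcal N))_{\mathfrak n^0}\to\mathcal N.$$
Applied termwise to resolutions, these define transformations $R\Gamma\circ\Delta_i\to\mathrm{id}$ and $\Delta_i\circ R\Gamma\to\mathrm{id}$. After forgetting the group action, they are isomorphisms by Lemma 3.4 and Proposition 3.3. ∎

## 4. Equivariant sheaves on the two towers

This section identifies $\mathrm{Sh}(\Omega)$ with $\mathrm{Sh}(X')$ and expresses $\mathcal{JL}$ through this identification.

Let $\mathrm{Sh}(\mathcal M)$ be the category of $G\times G'$-equivariant sheaves of $\mathscr A$-modules, in the sense of §2.3, that are killed by $\mathfrak n^0$ and $\mathfrak n'^0$. Write $\pi^*$ and $\pi'^*$ for pullback followed by extension of scalars to $\mathscr A$.

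**Proposition 4.1.** *The functors*
$$\mathrm{Sh}(\Omega)\xrightarrow{\ \pi^*\ }\mathrm{Sh}(\mathcal M)\xleftarrow{\ \pi'^*\ }\mathrm{Sh}(X')$$
*are exact equivalences. The equivalence $\mathrm{Tr}=(\pi'^*)^{-1}\pi^*$ matches the actions of $\mathfrak m^0$ and $\mathfrak m'^0$.*

*Proof.* Both functors land in $\mathrm{Sh}(\mathcal M)$ by Proposition 2.2(1). We show that $\mathcal E\mapsto(\pi'_*\mathcal E)^G$ is inverse to $\pi'^*$.

*Step 1: reduction to stalks.* For $K=\mathrm{GL}_n(\mathcal O_F)$, the étale map $\mathcal M/K\to X'$ has local sections [GH]. So locally on $X'$ the torsor $\mathcal M$ is induced from a $K$-torsor, which is proper with profinite fibres. It suffices to work over one point $x\in X'$.

Let $R=\mathscr O_x$. Let $A$ and $E$ be the sections of $\mathscr A$ and $\mathcal E$ on the fibre of this $K$-torsor. Proposition 2.2(2) and (3) pass to these filtered colimits.

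*Step 2: descent.* After decomposing $A$ by idempotents, we may apply Lemma 2.1. Together with Proposition 2.2(2), it gives
$$(C^{\rm la}(K)\otimes E)^{\mathfrak n^0}=(C^{\rm la}(K)\otimes A)^{\mathfrak n^0}\otimes_AE=A\otimes_RE.$$
Since $\mathfrak n^0$ kills $E$, the orbit map $E\to C^{\rm la}(K)\otimes E$ lands in this submodule.

The resulting map $E\to A\otimes_RE$ is $A$-linear for the first factor. It is counital and coassociative because the orbit map is. It is therefore a descent datum along $R\to A$, with equalizer $E^K$.

By Proposition 2.2(3), the functor $A\otimes_R-$ is exact and faithful. Faithfully flat descent gives $A\otimes_RE^K=E$, and $(A\otimes_RN)^K=N$ for every solid $R$-module $N$. The commuting action of $G'$ and the vanishing of $\mathfrak n'^0$ descend as well.

The same proof applies to $\pi$, since $\mathcal M/\mathcal O_D^\times$ is a disjoint union of copies of $\Omega$.

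*Step 3: the Levi actions.* The bundle $\mathfrak p^0\times_{\mathfrak m^0}\mathfrak p'^0$ acts $\mathscr A$-linearly on $\pi^*\mathcal N=\pi'^*\mathrm{Tr}\,\mathcal N$. It acts on sections of $\mathcal N$ through $\mathfrak m^0$, and on sections of $\mathrm{Tr}\,\mathcal N$ through $\mathfrak m'^0$. So these two actions agree. ∎

By (H1) and (H2), the equivalence
$$\Phi(\mathcal N)=\mathrm{Tr}(\omega^{-1}\otimes\mathcal N)$$
is $Z$-linear, and it identifies $\widetilde Z$ with $\widetilde Z'$ as $Z$-algebras. We number the idempotents on $X'$ accordingly. Thus $\Phi$ gives equivalences
$$\mathrm{Sh}(\Omega)_i\simeq\mathrm{Sh}(X')_i.$$

We can now make the equivariant meaning of $\mathcal{JL}$ precise. Put $\nu(\sigma)=(\pi'_*(\widehat{\mathscr O}\otimes\sigma))^G$. On a small affinoid, the pro-étale cohomology of $\mathcal F_\sigma\otimes\widehat{\mathscr O}$ is
$$R\Gamma(K,R\Gamma(\mathcal U,\widehat{\mathscr O})\otimes\sigma)=R\Gamma(K,A\otimes\sigma).$$
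This uses Proposition 2.2(2) and the projection formula for locally analytic vectors [DRC, §2.3]. The complex lies in degree zero when $\sigma$ is cofree. Hence $\mathcal{JL}(\sigma)=R\Gamma(X',R\nu(\sigma))$.

**Proposition 4.2.** *There is a natural isomorphism $R\nu(\sigma)=\Phi(j^*\Delta\sigma)[-d]$.*

*Proof.* A $G$-invariant section of $\mathscr A\otimes\sigma$ is killed by $\mathfrak n^0$. By flatness,
$$(\mathscr A\otimes\sigma)^{\mathfrak n^0}=\pi^*\bigl((\mathscr O_\Omega\otimes\sigma)^{\mathfrak n^0}\bigr).$$
Thus $\nu=\Phi j^*\Delta^0$. The functors $\Phi$ and $j^*$ are exact, so we may derive this identity. ∎

In the same way, the direct image of $\mathcal F_\tau\otimes\widehat{\mathscr O}$ on $\Omega$ is
$$R\nu'(\tau)=\mathrm{Tr}^{-1}(\omega'^{-1}\otimes\Delta'\tau)[-d]=\Phi^{-1}(\Delta'\tau)[-d].\tag{4.1}$$

## 5. Generic $\mathfrak n$-cohomology

The goal of this section is the following theorem, which makes no assumption on the action of $Z$.

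**Theorem 5.1.** *If $\sigma\in D(G)$ and $j^*\Delta\sigma=0$, then $\sigma=0$.*

Write $X$ as the space of lines in an $F$-vector space $V$ of dimension $n$. Then $Y$ is the space of flags $0=V_0\subset V_1\subset\dots\subset V_n=V$. Let $\mathfrak u^0\subset\mathscr O_Y\otimes\mathfrak g$ be the bundle of nilradicals of the Borel subalgebras, and put
$$\mathcal L=\mathrm{CE}(\mathfrak u^0,\mathscr O_Y\otimes\sigma).$$
The diagonal action of $\mathfrak g$ commutes with the differential of $\mathcal L$.

Let $\Sigma_r\subset Y$ be the set of points at which $V_r$ lies in a rational hyperplane. Thus $\Sigma_1=q^{-1}(X\setminus\Omega)$ and $\Sigma_n=\emptyset$.

**Lemma 5.2.** *Let $1\le r<n$. If $\mathcal L$ is exact outside $\Sigma_r$, then it is exact outside $\Sigma_{r+1}$.*

*Proof.* Let $Y\to Y_r$ be the $\mathbb P^1$-bundle that forgets $V_r$. Fix $y\in Y_r$ such that $V_{r+1}(y)$ lies in no rational hyperplane. Let $P=\mathbb P^1_{\mathcal H(y)}$ be its fibre, and let $R=\mathscr O_{Y_r,y}$. We must prove that $\mathcal L$ is exact at every point of $S=P\cap\Sigma_r$.

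*Step 1: the set $S$ is profinite.* The rational hyperplanes containing $V_{r-1}(y)$ form a compact set. Its image under $H\mapsto H\cap V_{r+1}(y)$ is $S$. So $S$ is a compact subset of $\mathbb P^1(\mathcal H(y))$. In particular it is profinite, and it cannot contain all of $\mathbb P^1(C)$.

We may therefore choose a basis $v_1,\dots,v_n$ of $R\otimes_FV$, adapted to the partial flag, such that the point
$$\infty:\quad V_r=V_{r-1}+\langle v_r\rangle$$
is not in $S$. Away from $\infty$, use the coordinate $u$ defined by $V_r=V_{r-1}+\langle v_{r+1}+uv_r\rangle$.

Let $e\in R\otimes\mathfrak g$ send $v_{r+1}$ to $v_r$ and kill the other basis vectors. It stabilizes the partial flag, so its vector field is vertical. Hence $e$ acts $R$-linearly on the complex $\mathcal L|_P$.

*Step 2: the operator $e$ is invertible on cohomology.* Let $\mathfrak u_r\subset R\otimes\mathfrak g$ be the nilradical of the stabilizer of the partial flag, and put $N=\mathrm{CE}(\mathfrak u_r,R\otimes\sigma)$.

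The stalk $\mathcal L_\infty$ is exact, and $1/u$ acts injectively on its terms. So its reduction modulo $1/u$ is exact. This reduction is
$$\mathrm{CE}(\mathfrak u_r+Re,R\otimes\sigma)=\operatorname{fib}(e\colon N\to N).$$
Thus $e$ is a quasi-isomorphism of $N$.

Let $\omega_P=\mathfrak u^0/\mathfrak u_r$ be the relative canonical bundle. The Hochschild–Serre filtration on $\omega_P\otimes\mathcal L|_P$ is stable under $e$. Its two graded pieces are
$$\omega_P\otimes_RN\qquad\text{and}\qquad\mathscr O_Y|_P\otimes_RN[-1].$$
We have $R\Gamma(P,\mathscr O_Y)=R$ and $R\Gamma(P,\omega_P)=R[-1]$. So $R\Gamma(P,\omega_P\otimes\mathcal L)$ is an $e$-equivariant extension of $N[-1]$ by itself, and $e$ is invertible on its cohomology.

The cohomology sheaves of $\mathcal L|_P$ are supported on $S$. Since $S$ is profinite,
$$H^k(P,\omega_P\otimes\mathcal L)=\Gamma(S,\omega_P\otimes\mathcal H^k(\mathcal L)).$$
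Sections over a clopen subset of $S$ form an $e$-stable direct summand. So $e$ is invertible on them, and hence on stalks. The form $du$ is $e$-invariant, so $e$ is invertible on $H^k(\mathcal L_w)$ for every $w\in S$.

*Step 3: integrating $e$.* Let $w\in S$ come from the rational linear form $h$. Then $w$ is the zero of
$$\xi=u-a,\qquad a=-h(v_{r+1})/h(v_r)\in R.$$
Hence $\mathscr O_{Y,w}=C\{\xi\}\otimes R$, where $C\{\xi\}$ is the ring of convergent germs.

Since $\sigma$ is locally analytic, it is a comodule over the germs of analytic functions at $1\in G$. We may evaluate these germs at $\exp(\xi e)=1+\xi e$, taking the identity at the other embeddings. This defines an automorphism $\exp(\xi e)$ of $\mathscr O_{Y,w}\otimes\sigma$, compatible with the adjoint action.

The element $\exp(\xi e)$ carries the flag at $u=a$ to the universal flag. It therefore induces an isomorphism of complexes
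$$C\{\xi\}\otimes(\mathcal L_w/\xi)\xrightarrow{\ \sim\ }\mathcal L_w,$$
under which $e$ becomes $-\partial/\partial\xi$. Thus
$$H^k(\mathcal L_w)=C\{\xi\}\otimes H^k(\mathcal L_w/\xi),$$
and $e$ kills the summand $1\otimes H^k(\mathcal L_w/\xi)$. By Step 2 this summand vanishes. Hence $H^k(\mathcal L_w)=0$. ∎

*Proof of Theorem 5.1.* The Hochschild–Serre filtration for $q^*\mathfrak n^0\subset\mathfrak u^0$ is finite. Its graded pieces are shifts of $q^*\Delta\sigma$ tensored with vector bundles. So $\mathcal L$ is exact outside $\Sigma_1$. By Lemma 5.2 and induction, it is exact everywhere.

GAGA and (3.1) now give
$$0=R\Gamma(Y,\omega_Y\otimes\mathcal L)[\dim Y]=R\Gamma(Y,\widetilde{\mathscr D}_Y)\otimes^L_U\sigma\cong\sigma^{\oplus n!}.\qquad∎$$

## 6. The Jacquet–Langlands correspondence

We now combine the three preceding sections and draw the consequences announced in the introduction.

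### 6.1. The main theorem

**Theorem 6.1.** *Assertions (1)–(3) of Theorem 1.2 hold for $\mathcal{JL}\colon D(G)_T\to D(G')_T$. They also hold for $D(G)_\chi\to D(G')_\chi$ whenever $\chi$ is regular.*

*Proof.* By Proposition 4.2, $\mathcal{JL}$ is the direct sum of the composites
$$\mathcal{JL}_i\colon\ D(G)_T\xrightarrow{\Delta_i[-d]}D(\mathrm{Sh}(X)_i)\xrightarrow{\ j^*\ }D(\mathrm{Sh}(\Omega)_i)\xrightarrow{\ \Phi\ }D(\mathrm{Sh}(X')_i)\xrightarrow{R\Gamma}D(G')_T.$$
Every arrow except $j^*$ is an equivalence, by Theorem 3.5 and Proposition 4.1. The last one uses that $\pi'$ is onto the whole of $X'$.

(1) The functor $j_!$ is a fully faithful left adjoint of $j^*$. So $\mathcal{JL}_i$ has the fully faithful left adjoint
$$\mathrm{Dr}_i(\tau)=R\Gamma_c(\Omega,\Phi^{-1}\Delta'_i\tau)[d].$$
By (4.1), the sum of the $\mathrm{Dr}_i(\tau)$ is $R\Gamma_c(\Omega,\mathcal F_\tau\otimes\widehat{\mathscr O})[2d]$. An exact functor with a fully faithful adjoint is the Verdier quotient by its kernel.

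(2) If $\mathcal{JL}_i\sigma=0$, then $\sigma=R\Gamma(X\setminus\Omega,\Delta_i\sigma)$. Let $X_r\subset X$ be the locus where the smallest rational subspace containing the line has dimension $r$. The strata $X_1,\dots,X_d$ partition $X\setminus\Omega$, and each union $X_1\cup\dots\cup X_r$ is closed.

Taking the rational span defines a continuous equivariant map $f_r\colon X_r\to\mathrm{Gr}_r(F)$. So $\sigma$ has a finite filtration with graded pieces
$$R\Gamma_c(X_r,\Delta_i\sigma)=\Gamma(\mathrm{Gr}_r(F),Rf_{r!}\Delta_i\sigma).$$

(3) If all $\mathcal{JL}_i\sigma$ vanish, then $j^*\Delta\sigma=0$, so $\sigma=0$ by Theorem 5.1. By adjunction, the images of the $\mathrm{Dr}_i$ have zero right orthogonal, so they generate. The functor $(\mathcal{JL}_i)_i$ is conservative, has a left adjoint and preserves colimits. It is monadic by [Lur, Theorem 4.7.3.5].

All these functors are $T$-linear and preserve colimits. They therefore preserve the complexes supported at a closed point of $\operatorname{Spec}T$. By §2.2, this gives the statements for $\chi$. ∎

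### 6.2. Applications

**Corollary 6.2.** *Let $\sigma\in D(G)$.*

1. *If $\mathcal{JL}(\sigma)=0$, then $\sigma[\delta^{-1}]=0$. In particular, let $\Pi$ be an admissible unitary Banach representation with all $\mathcal S^k(\Pi)=0$. Then $\delta$ is locally nilpotent on $\Pi^{\rm la}\widehat\otimes C$.*
2. *If $R\Gamma(X',R\nu(\sigma)\otimes\mathscr O_{X'}(k))=0$ for $0\le k\le d$, then $\sigma=0$.*

*Proof.* For (1), apply Theorem 6.1 to $T\otimes_Z\sigma$, and then use (1.1).

For (2), put $\mathcal N=R\nu(\sigma)$. The Koszul complex on $X'$ shows that $R\Gamma(\mathcal N(k))=0$ for all $k\ge0$. Take the colimit along a homogeneous coordinate. This gives $R\Gamma(\mathcal N[z])=0$, where $\mathcal N[z]$ is the localization of $\mathcal N$ along the hyperplane at infinity of the corresponding chart.

For $x$ in that chart, apply $\mathscr O_x\otimes^L_{C[z]}-$. Lemma 3.2 gives $\mathcal N_x=0$. Hence $\mathcal N=0$, and $\sigma=0$ by Proposition 4.2 and Theorem 5.1. ∎

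**Corollary 6.3.** *Let $y\in\mathcal M(C)$, and put $z=\pi(y)$ and $z'=\pi'(y)$. For $\sigma\in D(G)_T$ there are natural isomorphisms*
$$H^k(\mathfrak n_z,\sigma)_i\cong H_{-k}(\mathfrak n'_{z'},\mathcal{JL}_i\sigma)_i,$$
*equivariant for the stabilizer of $y$ in $G\times G'$. The subscripts denote the $i$-th summands for the action of the centre of the enveloping algebra of the Levi.*

*Proof.* Put $\mathcal N=\omega^{-1}\otimes j^*\Delta_i\sigma[-d]$. By Theorem 3.5 on $X'$, we have $\mathrm{Tr}\,\mathcal N=\Delta'_i\mathcal{JL}_i\sigma$. Take the derived fibre at $y$ of the isomorphism $\pi^*\mathcal N\cong\pi'^*\mathrm{Tr}\,\mathcal N$, and use (3.2). ∎

At a point with complex multiplication by an extension $E/F$ of degree $n$, the stabilizer contains the elliptic torus $E^\times$. Osborne's formula for real groups expresses characters through $\mathfrak n$-cohomology. In this sense Corollary 6.3 is the Jacquet–Langlands character identity, in a form that needs no traces.

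**Corollary 6.4.** *For a finite-dimensional smooth representation $\tau$ of $D^\times$, let $\mathcal V_\tau$ be the bundle on $\Omega$ defined by the Drinfeld tower. Put $\pi_k(\tau)=H^d_c(\Omega,\Omega^k_\Omega\otimes\mathcal V_\tau)$ for $0\le k\le d$. Then, in the categories of solid locally analytic representations,*
$$\operatorname{Ext}^m_G(\pi_k(\tau),\pi_k(\tau'))\cong\operatorname{Ext}^m_{D^\times}(\tau,\tau')\qquad(m\ge0).$$

*Proof.* The infinitesimal character of $\tau$ is that of the trivial representation, which is regular. By (4.1), the $k$-th cohomology sheaf of $R\nu'(\tau)$ is $\Omega^k_\Omega\otimes\mathcal V_\tau$. The centre of $\mathfrak m$ acts on these $n$ sheaves by distinct characters. So, placed in their respective degrees, they are the $n$ summands of $R\nu'(\tau)$.

Since $\Omega$ is smooth and Stein, the compactly supported cohomology of a vector bundle lies in degree $d$. Thus $\pi_k(\tau)[d-k]=\mathrm{Dr}_i(\tau)$ for an index $i$ that depends only on $k$. The claim follows from the full faithfulness of $\mathrm{Dr}_i$. ∎

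## References

- [Ard] K. Ardakov, *Equivariant $\mathcal D$-modules on rigid analytic spaces*, Astérisque 423 (2021).
- [Bad] A. I. Badulescu, *Jacquet–Langlands et unitarisabilité*, J. Inst. Math. Jussieu 6 (2007).
- [BB1] A. Beilinson, J. Bernstein, *Localisation de $\mathfrak g$-modules*, C. R. Acad. Sci. Paris 292 (1981).
- [BB2] A. Beilinson, J. Bernstein, *A generalization of Casselman's submodule theorem*, Progr. Math. 40 (1983).
- [Ber] V. Berkovich, *Spectral theory and analytic geometry over non-Archimedean fields*, AMS, 1990.
- [DPS] G. Dospinescu, V. Paškūnas, B. Schraen, *Gelfand–Kirillov dimension and the $p$-adic Jacquet–Langlands correspondence*, J. reine angew. Math. 801 (2023).
- [DRC] G. Dospinescu, J. E. Rodríguez Camargo, *A Jacquet–Langlands functor for $p$-adic locally analytic representations*, arXiv preprint, 2024.
- [GH] B. Gross, M. Hopkins, *Equivariant vector bundles on the Lubin–Tate moduli space*, Contemp. Math. 158 (1994).
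- [HW] Y. Hu, H. Wang, *On some mod $p$ representations of quaternion algebra over $\mathbb Q_p$*, Compos. Math. 160 (2024).
- [Jia] Y. Jiang, *Differential operators on locally analytic Shimura varieties*, arXiv:2604.09116; *Classicality for Hilbert modular forms*, arXiv:2605.18426.
- [Koh] J. Kohlhaase, *Lubin–Tate and Drinfeld bundles*, Tohoku Math. J. 63 (2011).
- [LSW] Z. Li, B. Su, Z. Wu, *Locally analytic vectors in the completed cohomology of quaternionic Shimura curves*, arXiv:2601.13625.
- [Lur] J. Lurie, *Higher Algebra*, 2017.
- [Pan] L. Pan, *On locally analytic vectors of the completed cohomology of modular curves II*, arXiv:2209.06366.
- [Paš] V. Paškūnas, *On some consequences of a theorem of J. Ludwig*, J. Inst. Math. Jussieu 21 (2022).
- [RC1] J. E. Rodríguez Camargo, *Geometric Sen theory over rigid spaces*, arXiv:2205.02016.
- [RC2] J. E. Rodríguez Camargo, *Locally analytic completed cohomology*, arXiv:2209.01057.
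- [RJRC] J. Rodrigues Jacinto, J. E. Rodríguez Camargo, *Solid locally analytic representations*, arXiv:2305.03162.
- [Sch1] P. Scholze, *On the $p$-adic cohomology of the Lubin–Tate tower*, Ann. Sci. ENS 51 (2018).
- [Sch2] P. Scholze, *Geometrization of the real local Langlands correspondence*, lecture notes, 2024.
- [Tay] J. Taylor, *Equivariant vector bundles with connection on Drinfeld symmetric spaces*, arXiv:2406.14543; *The categories of Lubin–Tate and Drinfeld bundles*, arXiv:2503.24221.
- [Xia] Y. Xiao, *On the cohomological amplitude of the locally analytic Jacquet–Langlands functor*, arXiv:2611.12608.
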